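\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,sectsty}
\usepackage{palatino}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\Fl{\overline{\mathbb{F}}_\ell}
\def\Zl{\overline{\mathbb{Z}}_\ell}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\bG{\mathbf{G}}
\def\bK{\mathbf{K}}
\def\mc#1{\mathcal{#1}}
\def\mf#1{\mathfrak{#1}}
\def\tx#1{\mathrm{#1}}
\def\tr{\operatorname{tr}}
\def\Bun{\mathrm{Bun}}
\def\ind{\operatorname{c-Ind}}
\def\hat{\widehat}
\def\rw{\rightarrow}
\def\pf{\noindent\textbf{Proof: }}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{fct}[thm]{Fact}
\sectionfont{\center\sc\normalsize}
\subsectionfont{\bf\normalsize}
\numberwithin{equation}{section}

\begin{document}

\begin{center}\large\sc Smooth transfer in positive characteristic via isocrystals\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
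\end{center}

\begin{abstract}
Let $F$ be a local field of characteristic $p$. We prove that every test function on a connected reductive group over $F$ has a transfer to the quasi-split inner form, with no condition on $p$ or on the group. This was known for inner forms of $\tx{GL}_n$, and for $p$ larger than an unspecified bound. We deduce the existence of transfer for unramified cyclic base change in the same generality. Both proofs rest on the description of inner forms by isocrystals.
\end{abstract}

A comparison of trace formulas needs a supply of matching test functions. In the basic case one has a connected reductive group $G'$ over a local field, with quasi-split inner form $G$, and asks whether each test function on $G'$ has the same stable orbital integrals as some test function on $G$. Over $p$-adic fields this is a theorem of Waldspurger \cite{Wal97}. His proof passes to the Lie algebra by semi-simple descent and the exponential map, and neither tool is available in small positive characteristic. Over local function fields the problem has remained open; see \cite[\S3.10]{LM17}. Badulescu \cite{Bad03} solved it for inner forms of $\tx{GL}_n$. Gordon and Hales \cite{GH15} obtained endoscopic transfer when $p$ exceeds an unspecified bound depending on the root data. Recently Bartling and Ito \cite{BI26} proved the endoscopic and base change fundamental lemmas in every characteristic; see also \cite{Fen17,Jia26}. These last results concern particular functions on unramified groups.

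In this paper we settle the problem for all groups and all $p$. The starting point is an idea of Kottwitz, developed by Kaletha \cite{Kal14} for supercuspidal $L$-packets: inner forms should be realized by basic isocrystals and treated all at once. The rational classes inside an elliptic stable class with centralizer $T$ then form a torsor under $\mathbf B(T)=X^*(\hat T^\Gamma)$. They can be moved by cocharacters of $T$ and analyzed by Fourier inversion on $\hat T^\Gamma$. In \cite{Kal14} this structure produces $L$-packets. Here it produces test functions.

To state the results, let $F$ be a local field of characteristic $p$, let $G'$ be any connected reductive $F$-group, and let $G$ be its quasi-split inner form. Strongly regular stable classes in both groups are labeled by points $a$ of their common Steinberg quotient. Our first main result (Theorem \ref{thm:main}) is that for every $f'\in C_c^\infty(G'(F))$ there exists $f\in C_c^\infty(G(F))$ with
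\[ SO_a(f)=SO_a(f') \]
for all strongly regular $a$. The right side is zero if $a$ does not come from $G'(F)$. We prove more: the same pair of functions makes sense, and matches, over all sufficiently ramified $p$-adic fields with the same residue field as $F$.

Our second main result (Theorem \ref{thm:bc}) concerns the unramified extension $F_r/F$ of any degree $r$, possibly divisible by $p$. For every $\phi\in C_c^\infty(G'(F_r))$ there exists $f\in C_c^\infty(G(F))$ with
\[ SO_a(f)=STO_a(\phi), \]
where the right side is the stable twisted orbital integral. The link between the two results is that a twisted conjugacy class is an isocrystal together with an automorphism.

Like Badulescu, we use close local fields \cite{Kaz86b}. The function $f'$ can be moved to highly ramified $p$-adic fields, where it has transfers. The difficulty is that nothing bounds the level or the support of these transfers as the ramification grows, so one cannot pass to a limit. We construct a candidate over $F$ itself by means of the Hecke operators of Fargues and Scholze \cite{FS21}, and show that it specializes to a transfer. The possible obstruction comes from non-basic isocrystals. It vanishes in a Grothendieck group, because their automorphism groups have a larger split center than $G$.

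We rely on Li-Huerta's construction of $\Bun_G$ over a family of close fields \cite{LH24}, and on the character formula of Hansen, Kaletha and Weinstein \cite{HKW22} in characteristic zero. The use of that formula to average over a stable class is due to Fu \cite{Fu25}; see also \cite{Han26}. Viewing stable orbital integrals as measures on the Steinberg quotient follows \cite{FLN10}. The description of twisted classes that we use is familiar from the work of Kottwitz \cite{Kot92} and Shin \cite{Shi10} on counting points. The new ingredients are the specialization argument of Section \ref{sec:spec} and a reduction to cuspidal functions that is uniform in the field.

The paper is organized as follows. Section \ref{sec:fam} explains how functions, complexes of representations and Jacquet modules spread out from $F$ to nearby $p$-adic fields. Section \ref{sec:cusp} attaches cuspidal functions to complexes of finite length, and decomposes an arbitrary function into these and contributions of Levi subgroups. Section \ref{sec:hecke} deals with Hecke operators. The two theorems are proved in Section \ref{sec:transfer}.

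No hypothesis is made on $p$, on the ramification of $G$, or on its center, and we do not use local integrability of characters over $F$. We do not treat endoscopic groups other than the quasi-split inner form, nor ramified base change.

\tableofcontents

\section{Notation and conventions}

Throughout, $F=\mathbb F_q((\varpi))$. The letter $k$ stands for any non-archimedean local field with residue field $\mathbb F_q$. We write $\varpi$ for its uniformizer, $\Gamma$ for its absolute Galois group, $\breve k$ for the completed maximal unramified extension, and $\sigma$ for the Frobenius.

Let $G$ be a connected reductive $k$-group, with dual group $\hat G\supset\hat T$ and Weyl group $W$. We write $\mathbf B(G)$ for the set of $\sigma$-conjugacy classes in $G(\breve k)$ and $G_b$ for the $\sigma$-centralizer of $b$. It is an inner form of a Levi subgroup of the quasi-split form, and this Levi subgroup is proper unless $b$ is basic. The Kottwitz map $\kappa$ identifies the basic classes with $X^*(Z(\hat G)^\Gamma)$. The classes of $H^1(k,G)$ are basic, and give the pure inner forms. See \cite{Kot97}, and \cite{Kot14} for positive characteristic.

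Let $A_G$ be the maximal split central torus, and put
\[ L=L_G=\{\lambda(\varpi)\mid\lambda\in X_*(A_G)\},\qquad \Lambda=\tx{Hom}(X^*(G)^\Gamma,\Z). \]
The valuation gives a homomorphism $v:G(k)\rw\Lambda$, which embeds $L$ with finite index $N$. Characters of $\Lambda$ are regarded as characters of $G(k)$. The objects $L,\Lambda,N$ are the same for all inner forms.

Let $\chi:G\rw\mf c$ be the Steinberg quotient, which is also common to all inner forms, and let $\mf c_\tx{sr}$ be its strongly regular locus. We treat test functions as measures $f=\varphi\,dg$ with $\varphi\in C_c^\infty(G(k))$. They form the Hecke algebra $\mc H(G(k))$. If $\gamma$ is strongly regular with centralizer $T$, we put
\[ O_\gamma(f)=\int_{T(k)\backslash G(k)}\varphi(x^{-1}\gamma x)\,dx/dt, \]
where $dx=dg$. The elements lying over a given $a\in\mf c_\tx{sr}(k)$, in all inner forms, have canonically isomorphic centralizers, and we use the same measure $dt$ for all of them. We let $SO_a(f)$ be the sum of $O_\gamma(f)$ over the conjugacy classes in $G(k)$ above $a$. Functions $f$ and $f'$ on two inner forms \emph{match} if $SO_a(f)=SO_a(f')$ for all $a\in\mf c_\tx{sr}(k)$.

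We write $R(G)$ for the complexified Grothendieck group of complex representations of finite length, and $i_M,r_M$ for normalized parabolic induction and restriction. The subspace $R_I(G)$ is spanned by the representations induced from proper Levi subgroups, and $R_L(G)$ by the irreducible representations on which $L$ acts trivially. In characteristic zero, $\Theta_\pi$ is the Harish-Chandra character of $\pi$.

Let $R$ be a $\Z[1/p]$-algebra. A complex of smooth $R[G(k)]$-modules is \emph{perfect} if it is quasi-isomorphic to a bounded complex of summands of finite sums of modules $\ind_K R$, with $K$ open and pro-$p$. These are the compact objects of the derived category. A complex is \emph{admissible} if its $K$-invariants are perfect over $R$ for all such $K$. If $R$ is a field, a perfect admissible complex has a finite-dimensional endomorphism algebra. Over $\C$, the perfect admissible complexes are exactly those whose total cohomology has finite length. An object on which $L$ acts is \emph{$L$-unipotent} if $l-1$ is a nilpotent endomorphism of it for each $l\in L$.

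\section{Families of local fields}\label{sec:fam}

\subsection{Spreading out}\label{sec:spread}

We use the family of \cite[\S2]{LH24}. Enumerate the $p$-adic fields with residue field $\mathbb F_q$ as $F_i$, $i\in\mathbb N$, each with a uniformizer $\varpi$. Put $F_\infty=F$ and $S=\mathbb N\cup\{\infty\}$. The ramification degree $e_i$ tends to infinity, and $O_{F_i}/\varpi^n=O_F/\varpi^n$ for $e_i\ge n$. These identifications make $\E=\bigsqcup_{s\in S}F_s$ a locally compact ring over $S$. Let $A$ be the ring of germs at $\infty$ of continuous sections of $\E$. By Newton's method it is a henselian local ring with residue field $F$.

``Almost all $i$'' means all but finitely many, and we discard finitely many $i$ whenever convenient. A quasi-projective $A$-scheme $X$ of finite presentation gives a locally profinite space $X(\E)=\bigsqcup X(F_s)$, which is compact if $X$ is projective. We will use three principles.

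\begin{enumerate}
\item The fiber $X(F)$ is the intersection of the open and closed subsets of $X(\E)$ lying over neighborhoods of $\infty$. Hence a compact open subset of $X(F)$, or a function $\varphi\in C_c^\infty(X(F))$, extends to $X(\E)$, and two extensions agree on almost all fibers. We write $\varphi_i$ for the resulting function on $X(F_i)$.

\item Near a point of $X(F)$ the inverse function theorem holds with a radius independent of $s$. Thus a smooth morphism induces an open map with local sections. Integration along its fibers against a relative gauge form preserves compactly supported locally constant functions, since in \'etale coordinates it only involves volumes of balls.

\item Reductive groups, maximal tori, and parabolic subgroups with Levi factors lift from $F$ to $A$, and so do isomorphisms between groups or torsors \cite[XXIV.1.21, XXVI]{SGA3}. A finite Galois extension of $F$ lifts to a finite \'etale $A$-algebra almost all of whose fibers are fields.
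\end{enumerate}

We write $\bG$ for a reductive $A$-group, $G_s$ for its fibers, and $G=G_\infty$. By (3), almost all $G_i$ have the same based root datum with Galois action as $G$, hence the same $Z(\hat G)^\Gamma$, $L$ and $\Lambda$. The scheme of parabolic subgroups is smooth and projective, and the orbit maps are smooth. So for almost all $i$ the finitely many orbits of lifts of standard parabolic subgroups of $G$ exhaust its $F_i$-points. The Steinberg quotient is defined over $\Z$ in the split case and commutes with base change, so by descent we have $\chi:\bG\rw\mf c$ over $A$.

Using a gauge form on $\bG$ we spread out elements of $\mc H(G(F))$. By (1) and (2), finitely many identities in $\mc H(G(F))$ remain true in $\mc H(G(F_i))$ for almost all $i$. In particular, sums of commutators spread out to sums of commutators. The same applies to inclusions and product decompositions among compact open subgroups.

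Let $\bG'$ be an inner form of $\bG$. We say that $f\in\mc H(G(F))$ and $f'\in\mc H(G'(F))$ \emph{match uniformly} if $f_i$ and $f_i'$ match for almost all $i$.

\begin{lem}\label{lem:limit}
Functions that match uniformly also match over $F$.
\end{lem}
\pf Over any $k$, the functions $f$ and $f'$ match if and only if $\chi_*f=\chi_*f'$ as measures on $\mf c(k)$. Indeed, the elements that are not strongly regular have measure zero. On $\mf c_\tx{sr}(k)$, the Weyl integration formula expresses $\chi_*f$ as the locally constant function $SO_a(f)$ times a fixed measure. That measure is obtained from $|D(t)|dt$ through the \'etale maps $T_\tx{sr}\rw\mf c_\tx{sr}$, where $D$ is the Weyl discriminant. It has full support and is the same for $G$ and $G'$.

Now let $\theta\in C_c^\infty(\mf c(F))$. By (2), the integral of $\theta\circ\chi$ against $f$ equals the integral of $\theta_i\circ\chi$ against $f_i$ for almost all $i$, and likewise for $f'$.\qed

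\subsection{Perfect complexes}

A perfect complex $P$ for $G(F)$ is described by finitely many matrices over the Hecke algebra, subject to finitely many identities. The same is true of morphisms and homotopies. So $P$ extends to a complex $\mathbf P$ of smooth representations of $\bG(\E)$ in the sense of \cite[\S1]{LH24}. It is built from summands of modules $\ind_\bK R$, with $\bK$ compact, open and fiberwise pro-$p$. We write $P_i$ for its fibers. Any finite collection of identities between morphisms holds on almost all fibers. In particular, $L$-unipotence spreads out. The construction is compatible with change of coefficients.

\begin{lem}\label{lem:twist}
Let $w:G(k)\rw\Z^d$ be a continuous homomorphism, and let $z_1,\dots,z_d$ be central elements whose images span a subgroup of finite index. Let $P$ be perfect, and assume $p_j(z_j)=0$ in $\tx{End}(P)$ for monic polynomials $p_j$ with invertible constant term. Then $P\otimes R[\Z^d]$ is perfect, where $G(k)$ acts on the second factor by translation through $w$. The same holds in families.
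\end{lem}
\pf Let $\tx{Kos}(X)$ be the Koszul complex of the $p_j(z_j)$ on $X$. Then $P$ is a direct summand of $\tx{Kos}(P)$. So it is enough to show that $\tx{Kos}(X)\otimes R[\Z^d]$ is perfect for $X=\ind_KR$. Let $Z$ be the group generated by the $z_j$, and $I\subset R[Z]$ the ideal generated by the $p_j(z_j)$. Then $\tx{Kos}(X)\simeq\ind_{KZ}(R[Z]/I)$. Since $R[Z]/I$ is finite free over $R$, the module $R[Z]/I\otimes R[\Z^d]$ with the diagonal action is finite free over $R[Z]$. Hence $\tx{Kos}(X)\otimes R[\Z^d]$ is a finite sum of copies of $X$.\qed

\subsection{Jacquet modules}

In this subsection the coefficients are complex.

\begin{lem}\label{lem:fl}
If the perfect complex $P$ has cohomology of finite length, then so does $P_i$ for almost all $i$.
\end{lem}
\pf Let $\mathbf Q=\mathbf{MU}$ lift a standard parabolic subgroup. The space $(\mathbf Q\backslash\bG)(\E)$ is compact, and the $\bK$-orbits of its sections are open. So $\bG(\E)$ is a finite disjoint union of double cosets $\mathbf Q(\E)g\bK$ with $g\in\bG(A)$. The fiberwise Jacquet module of $\ind_\bK\C$ is therefore a finite sum of modules $\ind_{\bK_g}\C$, where $\bK_g$ is the image of $\mathbf Q(\E)\cap g\bK g^{-1}$ in $\mathbf M(\E)$. Thus $r_M\mathbf P$ is a family of perfect complexes with fibers $r_MP_s$.

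The algebra $\tx{End}(r_MP)$ is finite-dimensional, so each member of a basis of $L_M$ satisfies a non-zero polynomial in it. The same polynomials vanish on $r_MP_i$ for almost all $i$. For such $i$, the cuspidal supports of the irreducible subquotients of $H^*(P_i)$ have only finitely many central characters on the groups $L_M$. Since $H^*(P_i)$ is finitely generated, it meets finitely many Bernstein components, and so only finitely many cuspidal supports occur. A finitely generated representation with this property has finite length.\qed

\begin{lem}\label{lem:adj}
Let $\mathbf Q=\mathbf{MU}$ be a parabolic subgroup of $\bG$, and let $h\in\mc H(M(F))$. There exists $r_M^*h\in\mc H(G(F))$ such that, for $s=\infty$ and for almost all $s\in\mathbb N$,
\[ \tr\pi((r_M^*h)_s)=\tr(r_M\pi)(h_s)\qquad\text{for all }\pi\in R(G_s). \]
\end{lem}
\pf Choose $z\in L_M$ strictly contracting $U$. Choose a small compact open subgroup with Iwahori decomposition $K=K_-K_MK_+$, such that $zK_+z^{-1}\subset K_+$, $z^{-1}K_-z\subset K_-$, and $h$ is bi-invariant under $K_M$. Write $e_K$ for its idempotent. By linearity we may assume $h=e_{K_M}me_{K_M}$. Choose $n\ge1$ such that $m'=mz^n$ satisfies the same two inclusions as $z$, and put $u=e_Kze_K$.

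By Bernstein's stabilization theorem \cite[Theorem 1]{Bus01}, applied to $\ind_K\C$, there is an $n_0$ such that $e_K\mc He_K$ is the direct sum of the kernel and the image of left multiplication by $u^{n_0}$, and $u$ is invertible on the image. The operator which is zero on the kernel and inverse to $u$ on the image commutes with right multiplication. It is therefore given by an element $d\in e_K\mc He_K$, and
\[ du=ud,\qquad d^2u=d,\qquad du^{n_0+1}=u^{n_0}. \]
Put $r_M^*h=\delta_Q(m)^{-1/2}\,e_Km'e_K\,d^n$.

Lift $m$ to $\mathbf M(A)$. The inclusions and identities above, and the value of $\delta_Q(m)$, persist on almost all fibers. On such a fiber let $\pi$ be admissible. By Jacquet's lemma the map $\pi^K\rw(\pi_U)^{K_M}$ is surjective, and its kernel is the generalized kernel of $u$. It intertwines $u$ with $z$ and $e_Km'e_K$ with $e_{K_M}m'e_{K_M}$. So $d$ vanishes on the kernel and induces $z^{-1}$ on the quotient. The formula follows.\qed

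We recall what is known in characteristic zero. A virtual character is stable if it is constant on strongly regular stable classes.

\begin{fct}[{\cite{Wal97,Ngo10}, \cite[\S6]{Art96}, \cite[XI]{MW16}}]\label{fct:zero}
Let $k$ be $p$-adic, $G$ quasi-split, and $G'$ an inner form.
\begin{enumerate}
\item Every element of $\mc H(G'(k))$ matches an element of $\mc H(G(k))$.
\item If $\Theta$ is a stable tempered virtual character of $G(k)$, then the function given by $\Theta'(\gamma')=\Theta(\gamma)$ for $\chi(\gamma')=\chi(\gamma)$ is a virtual character of $G'(k)$.
\item A function on $G(k)$ annihilated by all such $\Theta$ has vanishing stable orbital integrals.
\end{enumerate}
\end{fct}

The next lemma is a special case of a result of Hiraga \cite{Hir04}.

\begin{lem}\label{lem:levi}
In this situation let $M'U'$ be a parabolic subgroup of $G'$ and $MU$ the corresponding one of $G$. Let $h\in\mc H(M(k))$ and $h'\in\mc H(M'(k))$ match. If $f$ and $f'$ satisfy $\tr\pi(f)=\tr(r_M\pi)(h)$ and $\tr\pi'(f')=\tr(r_{M'}\pi')(h')$ for all $\pi,\pi'$, then $f$ and $f'$ match.
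\end{lem}
\pf Let $\Theta,\Theta'$ be as in Fact \ref{fct:zero}, and let $z\in L_M=L_{M'}$ strictly contract $U$. For strongly regular $m\in M(k)$ and large $n$, Casselman's theorem \cite{Cas77} gives
\[ (r_M\Theta)(mz^n)=\delta_{MU}(mz^n)^{-1/2}\,\Theta(mz^n), \]
and likewise on $G'$. The left side is a finite sum of exponentials in $n$, so it is determined by its values for large $n$. Hence $r_M\Theta$ is stable and agrees with $r_{M'}\Theta'$ on stably conjugate elements. By the Weyl integration formula,
\[ \Theta(f)=(r_M\Theta)(h)=(r_{M'}\Theta')(h')=\Theta'(f'). \]
If $f^\natural$ is any transfer of $f'$, the right side equals $\Theta(f^\natural)$. Apply Fact \ref{fct:zero}(3) to $f-f^\natural$.\qed

\section{Cuspidal functions}\label{sec:cusp}

\subsection{The functions}

Let $P$ be an $L$-unipotent perfect complex for $G(k)$. By Lemma \ref{lem:twist}, the complex $\widetilde P=P\otimes R[\Lambda]$ is perfect, and $\Lambda$ acts on it by translation. If $R$ is a field and $\pi$ is admissible, define a virtual representation of $\Lambda$ by
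\[ e(P,\pi)=\sum_n(-1)^n\big[\tx{Ext}^n_{G(k)}(\widetilde P,\pi)\big]. \]
It is additive in exact triangles in $P$. If $L$ acts trivially on $\pi$, then $v(L)$ acts unipotently on these groups.

For $R=\C$ and $t\in\Lambda$, let $f_{P,t}\in\mc H(G(k))$ be the Hattori--Stallings trace of the endomorphism $t$ of $\widetilde P$. It is defined modulo commutators, and
\[ \tr\pi(f_{P,t})=\tr(t\mid e(P,\pi)). \]
Since Lemma \ref{lem:twist} holds in families, for $k=F$ we have
\begin{equation}\label{eq:spread} (f_{P,t})_i\equiv f_{P_i,t} \end{equation}
modulo commutators, for almost all $i$.

Let $EP$ be the Euler--Poincar\'e pairing on $R_L(G)$, computed in the category of smooth representations of $G(k)/L$. Assume that $P$ has cohomology of finite length, so that it has a class in $R_L(G)$. For any character $\psi$ of $\Lambda$ we have
\begin{equation}\label{eq:psi} \tr(\pi\psi)(f_{P,t})=\psi(t)\tr\pi(f_{P,t}). \end{equation}
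If $P$ is irreducible, then $L$ acts freely on $\widetilde P$ with coinvariants $P\otimes\C[\Lambda/v(L)]$. By additivity we get, for general $P$ and $\pi\in R_L(G)$,
\begin{equation}\label{eq:ep} \tr\pi(f_{P,t})=\sum_{\psi\in\tx{Hom}(\Lambda/v(L),\C^\times)}\psi(t)^{-1}EP(P,\pi\psi). \end{equation}
Every irreducible representation has a twist in $R_L(G)$, so these two formulas determine all traces of $f_{P,t}$.

\begin{fct}\label{fct:ep}\
\begin{enumerate}
\item For any $k$, the radical of $EP$ is $R_L(G)\cap R_I(G)$.
\item Let $k$ be $p$-adic, let $P$ have cohomology of finite length, and let $\gamma$ be strongly regular. If $\gamma$ is elliptic and $v(\gamma)=t$, then $O_\gamma(f_{P,t})=N\,\Theta_P(\gamma^{-1})$, where the centralizer of $\gamma$ modulo $L$ has volume $1$. Otherwise $O_\gamma(f_{P,t})=0$.
\end{enumerate}
\end{fct}
\pf Opdam and Solleveld \cite[Theorems 2--4]{OS13} compute the Ext-groups between tempered representations of $G(k)$ in terms of $R$-groups, in any characteristic. For representations trivial on $L$, these groups are the tensor product of the Ext-groups for $G(k)/L$ with $H^*(L,\C)$, because $H^*(\Lambda,\C)\rw H^*(L,\C)$ is bijective. Removing this factor identifies $EP$ with Arthur's elliptic pairing of characters of $R$-groups. Its radical is spanned by the induced characters \cite[\S2]{Art93}. The Langlands classification then gives (1).

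By \eqref{eq:psi} and \eqref{eq:ep}, the function $f_{P,t}$ has the same traces as $N$ times the part, lying over $t$, of a pseudo-coefficient of $P$ on $G(k)/L$. So (2) is the formula for orbital integrals of pseudo-coefficients \cite{Kaz86a}, \cite[III.4]{SS97}. For non-compact center see \cite[\S\S5--6]{Art93}.\qed

\subsection{A decomposition of the Hecke algebra}

\begin{pro}\label{pro:dec}
Modulo commutators, $\mc H(G(F))$ is spanned by the functions $r_M^*h$, with $M$ a proper standard Levi subgroup, and the functions $f_{\pi,t}$, with $\pi\in R_L(G)$ irreducible.
\end{pro}
\pf By \cite[\S5]{BDK86} there are rational numbers $c_M$, indexed by the proper standard Levi subgroups, such that $1+\sum c_Mi_Mr_M$ annihilates $R_I(G)$. Given $f$, let $f^{(M)}$ be its constant term along $M$. Then $f+\sum c_Mr_M^*f^{(M)}$ has trace zero on $R_I(G)$. The space $R_I(G)$ is stable under unramified twists, so the same holds for the restriction $f_t$ of this function to each fiber $v^{-1}(t)$.

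The functional $\pi\mapsto\tr\pi(f_t)$ on $R_L(G)/(R_L(G)\cap R_I(G))$ is supported on finitely many Bernstein components. Each component contributes a finite-dimensional space \cite[\S3]{BDK86}, and distinct components are orthogonal for $EP$. By Fact \ref{fct:ep}(1), the functional is $EP(x,-)$ for some $x\in R_L(G)$. Extend $P\mapsto f_{P,t}$ linearly to $x$. By \eqref{eq:ep} and \eqref{eq:psi}, the function $f_{x,t}-Nf_t$ has trace zero on all irreducible representations. It is therefore a sum of commutators, by the spectral density theorem, which holds in any characteristic \cite{HL17}.\qed

\section{Hecke operators}\label{sec:hecke}

In this section $G$ is quasi-split and $\ell\ne p$ is a prime.

\subsection{Averaging over a stable class}

Let $R$ be $\Fl$, $\Zl$ or $\Ql$. We recall the following from \cite[V.4.1, V.7.1, VII.7, IX.2.2]{FS21}, valid for any $k$. The category $D(\Bun_G,R)$ is glued from the derived categories of the groups $G_c(k)$, for $c\in\mathbf B(G)$, along strata $j_c$. Each connected component contains exactly one basic stratum, which is open. An object is compact if and only if its stalks $j_c^*$ are perfect and almost all zero. It is universally locally acyclic (ULA) if and only if its stalks are admissible.

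Let $V$ be the Weyl module of $\hat G$ with highest weight $\mu$. The Hecke operator $T_V$ preserves compact objects and ULA objects, and commutes with change of coefficients. We forget the action of the Weil group. We normalize $T_V$ so that it carries the component of a basic $b$ to the component of $1$ when $Z(\hat G)^\Gamma$ acts on $V$ by $\kappa(b)$. In that case we put
\[ \mc T_V=j_1^*\,T_V\,j_{b!}. \]
The group $L$ acts by automorphisms of all $G$-bundles, hence on every object of $D(\Bun_G,R)$. On stalks this is the central action. It is compatible with $T_V$, because $L$ acts on the Hecke stack compatibly with both projections, and acts on the Satake sheaf through a connected group.

Let $\gamma\in G(k)$ be elliptic and strongly regular, with centralizer $T$. The conjugacy classes in $G_b(k)$ that are stably conjugate to $\gamma$ correspond bijectively to the fiber over $\kappa(b)$ of
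\begin{equation}\label{eq:bt} \mathbf B(T)=X^*(\hat T^\Gamma)\longrightarrow X^*(Z(\hat G)^\Gamma). \end{equation}
This is the parameterization of \cite[\S2.1]{Kal14}. Write $\gamma_\lambda$ for the class labeled by the image of $\lambda\in X_*(T)$.

\begin{fct}[{\cite[\S6.4, Theorem 6.5.2]{HKW22}}]\label{fct:hkw}
Let $k$ be $p$-adic, and let $\rho$ be a $\Ql$-representation of $G_b(k)$ of finite length. Then
\[ \Theta_{\mc T_V\rho}(\gamma)=(-1)^{\langle2\rho_G,\mu\rangle}\sum_{\lambda\in X_*(T)}\dim V[\lambda]\;\Theta_\rho(\gamma_\lambda). \]
\end{fct}

The formula is stated there with $j_{b*}$ in place of $j_{b!}$. The two versions are exchanged by Verdier duality. We identify $\Ql$ with $\C$.

\begin{lem}\label{lem:avg}
There are finitely many $V$ as above and constants $c_V\in\C$, depending only on $\kappa(b)$ and the based root datum with its Galois action, with the following property. For $k$ and $\rho$ as in Fact \ref{fct:hkw}, and every elliptic $a\in\mf c_\tx{sr}(k)$,
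\[ \sum_{\gamma\mapsto a}\ \sum_Vc_V\,\Theta_{\mc T_V\rho}(\gamma)=\sum_{\gamma'\mapsto a}\Theta_\rho(\gamma'), \]
where $\gamma$ and $\gamma'$ run over conjugacy classes in $G(k)$ and $G_b(k)$.
\end{lem}
\pf Put $Z=Z(\hat G)^\Gamma$, and let $n$ be the order of the group of automorphisms of $\hat T$ generated by $W$ and $\Gamma$. The group $\Sigma=\{s\in\hat T\mid s^n\in Z\}$ is $W$-stable and contains $Z$ with finite index. It contains the group $\hat T^\Gamma$ attached to any elliptic maximal torus. Indeed, for $s$ in that group, $s^n$ is a norm, so it lies in $(\hat T^\Gamma)^\circ=Z^\circ$.

The function on $\Sigma$ which equals $\kappa(b)$ on $Z$ and vanishes elsewhere is a linear combination of characters extending $\kappa(b)$. Extend these characters to $\hat T$ and average over $W$. The result can be written as $\sum c_V'\tr(-\mid V)$, where $Z$ acts on each $V$ by $\kappa(b)$. Put $c_V=(-1)^{\langle2\rho_G,\mu\rangle}c_V'$.

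As $G$ is quasi-split, both sides of the formula are empty unless there is some $\gamma$ above $a$. Let $T$ be its centralizer and $m=[\hat T^\Gamma:Z]$. All fibers of \eqref{eq:bt} have $m$ elements. By Fourier inversion on $\hat T^\Gamma$, the sum of $\sum_Vc_V'\dim V[\lambda]$ over all $\lambda$ with a given image in the fiber over $\kappa(b)$ equals $1/m$. So Fact \ref{fct:hkw} gives
\[ \sum_Vc_V\Theta_{\mc T_V\rho}(\gamma)=m^{-1}\sum_{\gamma'\mapsto a}\Theta_\rho(\gamma'). \]
Now sum over the $m$ classes $\gamma$ above $a$.\qed

\subsection{Bundles in a family}\label{sec:bun}

Let $\bG$ be quasi-split over $A$, let $\mc P$ be a $\bG$-torsor over $A$, and put $\bG'=\tx{Aut}(\mc P)$. Write $b_s\in\mathbf B(G_s)$ for the class of the fiber of $\mc P$.

\begin{lem}\label{lem:kappa}
We have $\kappa(b_i)=\kappa(b_\infty)$ for almost all $i$.
\end{lem}
\pf By \cite[\S13]{Kot14}, the class $b_\infty$ comes from $H^1(F,T)$ for an elliptic maximal torus $T$. Lift $T$ to $A$, and lift a finite Galois splitting field $F'$ to $A'/A$, with group $\Delta$. The fundamental class of $F'/F$ is the class of a cyclic algebra built from an unramified extension and $\varpi$. This algebra lifts to $A$ with the same invariant in every fiber, and it splits over the henselian ring $A'$. So there is a class in $H^2(\Delta,A'^\times)$ which is the fundamental class in every fiber. Its cup product with an element of $\hat H^{-1}(\Delta,X_*(T))$ is a torsor whose Tate--Nakayama invariant is constant. For a suitable element, the induced $\bG$-torsor is isomorphic to $\mc P$ over $F$, hence over $A$.\qed

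Let $C$ be a completed algebraic closure of $\mathbb F_q((t))$, and put $B=S\times\tx{Spa}\,C$. Adjoining all $q$-power roots of $\varpi$ to the ring of sections of $\E$ and completing gives a perfectoid ring. Its tilt is the ring of continuous maps $S\rw\mathbb F_q((t^{1/q^\infty}))$. This provides an untilt of $B$, hence a divisor of degree one on the curve over $B$. We base change all stacks to $B$ and make all modifications at this divisor. On a fiber the base change does not alter the category of sheaves \cite[V.2.3]{FS21}. We need the following from Li-Huerta's work.

\begin{fct}[{\cite[\S\S5--9]{LH24}}]\label{fct:lh}\
\begin{enumerate}
\item The $\bG$-bundles on the family of Fargues--Fontaine curves form a small v-stack $\Bun_\bG$ with fibers $\Bun_{G_s}$. The global functions on the curve over a test object $Y$ are the continuous maps $|Y|\rw\E$ over $S$.
\item The geometrically trivial bundles form an open substack, isomorphic to the classifying stack of $\bG(\E)$. Smooth representations of a locally profinite group over $S$ define sheaves on its classifying stack.
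\item The Hecke stack of modifications bounded by $\mu$ has projections $p_1,p_2$ to $\Bun_\bG$ that are proper, representable in spatial diamonds, and of finite transcendence dimension. It carries a Satake sheaf $\mc S_V$ which is ULA for $p_2$ and restricts on each fiber to that of \cite{FS21}.
\end{enumerate}
\end{fct}

Put $\mc D=D_{\text{\'et}}(\Bun_\bG,\Fl)$ and $\mc D_s=D(\Bun_{G_s},\Fl)$. By proper base change, the operator $T_V=p_{2!}(p_1^*(-)\otimes\mc S_V)$ commutes with the restrictions $\mc D\rw\mc D_s$.

\begin{lem}
The classifying stack of $\bG'(\E)$ is an open substack $j_b$ of $\Bun_\bG$, whose fibers are the strata $b_s$.
\end{lem}
\pf Choose a finite \'etale cover $A'/A$ trivializing $\mc P$. The group $\mathbf R=\tx{Res}_{A'/A}\bG$ is quasi-split. The quotient $X=\mathbf R/\bG$ is smooth and affine, being \'etale locally a power of $\bG$. A reduction of the trivial $\mathbf R$-bundle to $\bG$ is a section of $X$. By Fact \ref{fct:lh}(1) and (2), the $\bG$-bundles that become geometrically trivial as $\mathbf R$-bundles form an open substack isomorphic to $[X(\E)/\mathbf R(\E)]$. The torsor $\mc P$ comes from a point of $X(A)$ with stabilizer $\bG'$. Its orbit map is smooth, so the orbit is open and isomorphic to $\mathbf R(\E)/\bG'(\E)$.\qed

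\subsection{Specialization}\label{sec:spec}

A superscript $\omega$ denotes compact objects. Let $\mc D^*$ be the category of sequences $(X_i)$ with $X_i\in\mc D_i^\omega$, where two morphisms are identified if they agree for almost all $i$. It is triangulated and idempotent complete.

\begin{pro}\label{pro:psi}
There is an exact functor $\Psi:\mc D_\infty^\omega\rw\mc D^*$, compatible with the action of $L$, such that
\[ \Psi(j_{1!}Y)=(j_{1!}Y_i),\qquad\Psi(T_Vj_{b!}P)=(T_Vj_{b!}P_i) \]
for perfect complexes $Y$ of $G(F)$ and $P$ of $G'(F)$ over $\Fl$.
\end{pro}
\pf We first construct compact objects of $\mc D$. Let $\tx{Gr}$ be the fiber of $p_1$ over the trivial bundle. It is a spatial diamond over $B$ with an action of $\bG(\E)$. Let $U\rw\tx{Gr}$ be quasi-compact, separated and \'etale. The action of a sufficiently small $\bK$ lifts to $U$. Indeed, the unit section is the limit of the subgroups $\bK$, so the isomorphism between the two pull-backs of $U$, and its cocycle condition, descend to some $\bK$ \cite[11.23]{Sch17}.

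The stack $[U/\bK]$ is \'etale over the Hecke stack. Put $X_{U,\bK}=p_{2!}(\mc S_V|_{[U/\bK]})$. As $\mc S_V$ is ULA for $p_2$, we have for any $\mc F\in\mc D$
\begin{equation}\label{eq:hom} R\tx{Hom}(X_{U,\bK},\mc F)=R\Gamma\big([U/\bK],\mathbb D(\mc S_V)\otimes p_2^*\mc F\big), \end{equation}
where $\mathbb D$ is the relative Verdier dual. The diamond $U$ is spatial of finite cohomological dimension, and $\bK$ is fiberwise pro-$p$. So the right side commutes with direct sums, and $X_{U,\bK}$ is compact. Taking $\mu=0$ shows that $j_{1!}\ind_\bK\Fl$ is compact. Replacing the trivial bundle by $\mc P$ and taking $U=\tx{Gr}$ shows that $T_Vj_{b!}\ind_{\bK'}\Fl$ is compact. Hence $j_{1!}\mathbf Y$ and $T_Vj_{b!}\mathbf P$ are compact.

Next, the restrictions of the $X_{U,\bK}$ generate $\mc D_\infty$. Let $\mc F\in\mc D_\infty$ be right orthogonal to all of them. Every quasi-compact separated \'etale $U_\infty\rw\tx{Gr}_\infty$ extends to the family, again by \cite[11.23]{Sch17}. Passing to the limit over $\bK$ in \eqref{eq:hom} gives $R\Gamma(U_\infty,\mathbb D(\mc S_V)\otimes p_2^*\mc F)=0$ for all such $U_\infty$. Thus $\mathbb D(\mc S_V)\otimes p_2^*\mc F$ vanishes on $\tx{Gr}_\infty$. Since $\mc S_V$ is invertible on the open Schubert cell, $p_2^*\mc F$ vanishes there. This holds for all $\mu$, and every $G$-bundle is a modification of the trivial one \cite[III.3.1]{FS21}. So $\mc F=0$.

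Let $\iota$ be the closed immersion of the fiber at $\infty$. The functor $\iota_*$ commutes with direct sums, so $\iota^*$ preserves compact objects. Moreover $\iota_*\iota^*\mc F=\varinjlim\mc F|_{S'}$, where $S'$ runs over the neighborhoods of $\infty$. Hence for compact $X$,
\[ \tx{Hom}(\iota^*X,\iota^*\mc F)=\varinjlim\tx{Hom}(X|_{S'},\mc F|_{S'}). \]
So the category $\mc K$ of germs at $\infty$ of compact objects of $\mc D$ embeds fully faithfully in $\mc D_\infty^\omega$. It contains a set of generators, so $\mc D_\infty^\omega$ is its idempotent completion \cite{Nee92}. Restriction to the isolated points of $S$ is an exact functor $\mc K\rw\mc D^*$. It extends to an exact functor $\Psi$ on the idempotent completion \cite{BS01}. The group $L\subset\bG(A)$ acts on all these categories by automorphisms of bundles, compatibly with restriction, and hence with $\Psi$.\qed

We have no control over the support of $\Psi(X)$ when $X$ lives on a non-basic stratum. The next proposition shows that none is needed. Let $P$ be a perfect, admissible, $L$-unipotent complex for $G'(F)$ over $\Zl$. Let $V$ be such that $Z(\hat G)^\Gamma$ acts on it by $\kappa(b_\infty)$. Then $Y=\mc T_VP$ is a perfect, admissible, $L$-unipotent complex for $G(F)$. For almost all $i$ we have two complexes for $G(F_i)$, namely $Y_i$ and $X_i=\mc T_V(P_i)$. Both are perfect and $L$-unipotent. By Lemma \ref{lem:fl}, both have cohomology of finite length over $\Ql$.

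\begin{pro}\label{pro:key}
Assume $\ell\nmid N$, and extend scalars to $\Ql\cong\C$. For almost all $i$ and all $t\in\Lambda$, the functions $f_{X_i,t}$ and $f_{Y_i,t}$ have the same trace on every irreducible representation.
\end{pro}
\pf A bar denotes derived reduction to $\Fl$. The object $Z=T_Vj_{b!}\bar P\in\mc D_\infty$ is compact, ULA and $L$-unipotent, and lives on the component of $1$. It has a finite filtration whose graded pieces are $j_{1!}\bar Y$ and objects $j_{c!}Z_c$ with $c$ non-basic. Each $Z_c$ is perfect, admissible and $L$-unipotent.

Fix such a $c$. As $G_c$ is an inner form of a proper Levi subgroup, $A_{G_c}$ is strictly larger than $A_G$. So there are a continuous homomorphism $w:G_c(F)\rw\Z$ which is trivial on $L$, and a central element $z$ with $w(z)\ne0$. The algebra $\tx{End}(Z_c)$ is finite-dimensional, so $z$ satisfies a polynomial with non-zero constant term. By Lemma \ref{lem:twist} the complex $Z_c^\sharp=Z_c\otimes\Fl[\Z]$ is perfect. It is $L$-unipotent because $w(L)=0$. Translation by $1$, minus the identity, gives an exact triangle
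\[ Z_c^\sharp\longrightarrow Z_c^\sharp\longrightarrow Z_c. \]
Apply $j_{c!}$, then $\Psi$, and then $j_1^*$ on the fiber at $i$. For almost all $i$ we get a triangle of $L$-unipotent perfect complexes for $G(F_i)$ whose first two terms are equal. So $e(j_1^*\Psi(j_{c!}Z_c)_i,\bar\pi)=0$ for every admissible $\Fl$-representation $\bar\pi$. Only finitely many $c$ occur. By Proposition \ref{pro:psi} and additivity, for almost all $i$,
\begin{equation}\label{eq:modl} e(\bar X_i,\bar\pi)=e(\bar Y_i,\bar\pi)\qquad\text{for all admissible }\bar\pi. \end{equation}

Fix such an $i$. Let $\pi\in R_L(G_i)$ be irreducible, and assume that it has an admissible $\Zl$-lattice $\pi^\circ$. Then $R\tx{Hom}(\widetilde X_i,\pi^\circ)$ is a perfect complex of $\Zl$-modules with an action of $\Lambda$, on which $v(L)$ acts unipotently. Since $\ell\nmid N$, it is a direct sum of perfect complexes indexed by the characters of $\Lambda/v(L)$. The Euler characteristic of each summand is the same over $\Ql$ and over $\Fl$. The same applies to $Y_i$. So \eqref{eq:modl} implies $e(X_i,\pi)=e(Y_i,\pi)$.

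By a result deduced in \cite[\S6.5]{HKW22} from work of Dat, $R(G_i)$ is spanned by representations $i_M(\tau\psi)$, where $\tau$ is irreducible with an admissible lattice and $\psi$ is unramified. If $M=G_i$ and $L$ acts trivially on $\tau\psi$, then $\psi$ is integral, because $v(L)$ has finite index in $\Lambda$. Thus $R_L(G_i)$ is spanned, modulo $R_I(G_i)$, by the representations just treated. Both functions have trace zero on $R_L(G_i)\cap R_I(G_i)$, by \eqref{eq:ep} and Fact \ref{fct:ep}(1). Their traces therefore agree on $R_L(G_i)$, and by \eqref{eq:psi} they agree everywhere.\qed

\section{Transfer and base change}\label{sec:transfer}

\subsection{Transfer of cuspidal functions}

We keep the pure inner form $\bG'$ of Section \ref{sec:bun}. Let $\pi\in R_L(G')$ be an irreducible complex representation of $G'(F)$.

\begin{lem}\label{lem:lattice}
For all but finitely many $\ell$ there is an isomorphism $\C\cong\Ql$ under which $\pi$ has an admissible $\Zl$-lattice that is perfect.
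\end{lem}
\pf Embed $\pi$ in $i_M\tau$ with $\tau$ cuspidal. Up to roots of unity, the values of the central character of $\tau$ lie in a finitely generated subgroup of $\C^\times$. Apply Noether normalization to the ring generated by this subgroup. For all but finitely many $\ell$ we obtain an isomorphism $\C\cong\Ql$ under which the subgroup consists of $\ell$-adic units. Then $\tau$ has an admissible lattice \cite[II.4.12]{Vig96}. So does $i_M\tau$, and by intersection $\pi$ has one, say $\pi^\circ$.

By \cite[Theorems 2.4 and 3.1]{MS10}, the lattice $\pi^\circ$ has a finite resolution by finite sums of modules $\ind_JE$. Here $J$ is the stabilizer of a facet in the reduced building, and $E$ is a smooth $J/L$-module that is finite free over $\Zl$. Assume that $\ell$ does not divide the pro-order of any of the finitely many classes of compact groups $J/L$. Then $\ind_JE$ is a summand of a finite sum of modules $\ind_{KL}\Zl$ with $K$ pro-$p$. These are perfect, by the Koszul resolution for $L$.\qed

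\begin{pro}\label{pro:cusp}
For each $t\in\Lambda$, the function $f_{\pi,t}$ matches uniformly with an element of $\mc H(G(F))$.
\end{pro}
\pf Choose $\ell\nmid pN$ and a perfect complex $P\simeq\pi^\circ$ as in Lemma \ref{lem:lattice}. Take the $V$ and $c_V$ of Lemma \ref{lem:avg} for $\kappa(b_\infty)$. By Lemma \ref{lem:kappa} they serve for almost all $F_i$. Put
\[ f=\sum_Vc_V\,f_{\mc T_VP,t}\in\mc H(G(F)). \]
Let $i$ be large. By \eqref{eq:spread}, the function $(f_{\pi,t})_i$ has the orbital integrals of $f_{P_i,t}$. By \eqref{eq:spread}, Proposition \ref{pro:key} and spectral density, $f_i$ has the orbital integrals of $\sum c_Vf_{\mc T_V(P_i),t}$. The complexes $P_i$ and $\mc T_V(P_i)$ have cohomology of finite length over $\Ql$, so Fact \ref{fct:ep}(2) applies to them.

Both stable orbital integrals at $a$ vanish unless $a$ is elliptic and $v$ takes the value $t$ above $a$. In the remaining case they are
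\[ N\sum_{\gamma'\mapsto a}\Theta_{P_i}(\gamma'^{-1})\qquad\text{and}\qquad N\sum_{\gamma\mapsto a}\sum_Vc_V\,\Theta_{\mc T_V(P_i)}(\gamma^{-1}). \]
These are equal by Lemma \ref{lem:avg}, applied to the inverse stable class.\qed

\subsection{Inner forms}

\begin{thm}\label{thm:main}
Let $G'$ be a connected reductive group over a local field $F$ of positive characteristic, with quasi-split inner form $G$. Every $f'\in\mc H(G'(F))$ matches some $f\in\mc H(G(F))$. Given a lift of the inner twist to $A$, one can choose $f$ to match $f'$ uniformly.
\end{thm}
\pf A lift exists by Section \ref{sec:spread}, so by Lemma \ref{lem:limit} it is enough to prove the last statement. We use induction on the semi-simple rank. The case of tori is trivial.

We first reduce to a pure inner form of the same semi-simple rank. Let $\xi$ be the $\bG_\tx{ad}$-torsor defining $\bG'$, and let $\mathbf T\subset\bG$ be a maximal torus. Choose a finite \'etale cover $A'/A$ trivializing $\xi$, and put
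\[ \mathbf Z^+=\tx{Res}_{A'/A}\mathbf T_{A'},\qquad\bG^+=(\bG\times\mathbf Z^+)/Z(\bG). \]
The group $\bG^+$ is quasi-split, has center $\mathbf Z^+$, and contains $\bG$ as a closed normal subgroup with torus quotient. The obstruction to lifting $\xi$ to $\bG^+$ lies in $H^2(A,\mathbf Z^+)=H^2(A',\mathbf T)$. It is the image of the restriction to $A'$ of the obstruction in $H^2_\tx{fppf}(A,Z(\bG))$, so it vanishes. Hence the twist $\bG'^+\supset\bG'$ is a pure inner form of $\bG^+$.

Fix gauge forms on $\bG$ and $\bG^+/\bG$. They determine gauge forms on all four groups, and allow us to restrict test functions. A strongly regular element of $G$, with centralizer $T$, has the same geometric conjugacy class $G/T=G^+/T^+$ in $G$ and in $G^+$. The stable orbital integral is the integral over the rational points of this variety against an invariant gauge form. The same is true for $G'$. So on every fiber, matching functions on $G^+$ and $G'^+$ restrict to matching functions on $G$ and $G'$. Every $f'$ extends to $G'^+(F)$. We may therefore assume that $\bG'$ is a pure inner form.

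Apply Proposition \ref{pro:dec} to $G'$. A sum of commutators matches $0$ uniformly, and the functions $f_{\pi,t}$ are covered by Proposition \ref{pro:cusp}. It remains to treat $f'=r_{M'}^*h'$. Lift the parabolic subgroup to $\mathbf M'\mathbf U'$, and let $\mathbf{MU}\subset\bG$ be the parabolic subgroup of the same type. Then $\mathbf M'$ is an inner form of the quasi-split group $\mathbf M$, which has smaller semi-simple rank. By induction $h'$ matches uniformly with some $h$. By Lemmas \ref{lem:adj} and \ref{lem:levi}, $f'$ matches uniformly with $r_M^*h$.\qed

\subsection{Base change}

Let $G'$ and $G$ be as in Theorem \ref{thm:main}, and fix Haar measures, so that test functions are again functions. For $\delta\in G'(F_r)$ put $N_r\delta=\delta\sigma(\delta)\cdots\sigma^{r-1}(\delta)$. Then $\chi(N_r\delta)\in\mf c(F)$. For $a\in\mf c_\tx{sr}(F)$ and $\phi\in C_c^\infty(G'(F_r))$ define
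\[ STO_a(\phi)=\sum_\delta\int_{T_\delta(F)\backslash G'(F_r)}\phi(x^{-1}\delta\sigma(x))\,dx/dt. \]
The sum runs over the $\sigma$-conjugacy classes in $G'(F_r)$ with $\chi(N_r\delta)=a$. The twisted centralizer $T_\delta$ is the torus attached to $a$, and carries the measure used for $SO_a$.

\begin{thm}\label{thm:bc}
For every $\phi\in C_c^\infty(G'(F_r))$ there exists $f\in C_c^\infty(G(F))$ such that $SO_a(f)=STO_a(\phi)$ for all $a\in\mf c_\tx{sr}(F)$.
\end{thm}
\pf Regard $G'(\breve F)$ as an analytic group modeled on a Banach space over $F$. For $b\in G'(\breve F)$ consider the analytic map $\delta(g)=g^{-1}b\sigma(g)$. Its derivative at $1$ is $\tx{Ad}(b)\sigma-1$. By the Dieudonn\'e--Manin theorem this is surjective with finite-dimensional kernel. By the implicit function theorem, the $\sigma$-conjugacy class $[b]$ is open, and $\delta$ is a locally trivial principal $G_b'(F)$-bundle over it. In particular the support of $\phi$ meets finitely many classes, each in a compact open set. We may assume that it lies in one class $[b]$.

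By the same argument for $\sigma^r$, the map
\[ \gamma(g)=(b\sigma)^r(g\sigma^rg^{-1})^{-1} \]
is a locally trivial principal $G'(F_r)$-bundle over an open subset of $G'(\breve F)$. The conditions $\delta(g)\in G'(F_r)$ and $\gamma(g)\in G_b'(F)$ are equivalent, since both say that $b\sigma$ commutes with $g\sigma^rg^{-1}$. Let $X$ be the set of $g$ satisfying them. We obtain two principal bundles
\[ G'(F_r)\cap[b]\ \xleftarrow{\ \delta\ }\ X\ \xrightarrow{\ \gamma\ }\ \Omega, \]
where $\Omega\subset G_b'(F)$ is open and invariant under conjugation. We have $\gamma(g)=g\,N_r(\delta(g))\,g^{-1}$. The orbits of $G_b'(F)\times G'(F_r)$ on $X$ correspond both to twisted classes on the left and to conjugacy classes on the right. The stabilizer of $g$ maps isomorphically onto the twisted centralizer of $\delta(g)$ and onto the centralizer of $\gamma(g)$.

Choose a function in $C_c^\infty(X)$ whose integral along the fibers of $\delta$ is $\phi$, and let $f_b\in C_c^\infty(\Omega)$ be its integral along the fibers of $\gamma$. The twisted orbital integral of $\phi$ at $\delta(g)$ and the orbital integral of $f_b$ at $\gamma(g)$ both equal the integral of the chosen function over the orbit of $g$. The group $G_b'$ is an inner form of a Levi subgroup $M\subset G$. Writing $\mf c_M$ for the Steinberg quotient of $M$, we get
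\begin{equation}\label{eq:sto} STO_a(\phi)=\sum_{\mf c_M(F)\ni a_M\mapsto a}SO_{a_M}(f_b). \end{equation}

The function $D_{G/M}(m)=\det(1-\tx{Ad}(m)\mid\mf g/\mf m)$ descends to $\mf c_M$, and does not vanish on $\Omega$. Indeed, for $\gamma\in\Omega$ the operator $\gamma^{-1}(b\sigma)^r$ is conjugate to $\sigma^r$. So on the part of slope $s$ of the adjoint isocrystal, all eigenvalues of $\tx{Ad}(\gamma)$ have valuation $rs$. The part of slope zero is the Lie algebra of $G_b'$, and the claim follows.

By Theorem \ref{thm:main}, $f_b$ matches a function $f_M$ on $M(F)$. Multiply $f_M$ by the pull-back of the characteristic function of a compact open subset of $\mf c_M(F)$ that contains the image of the support of $f_b$ and avoids the zeros of $D_{G/M}$. Then $f_M$ still matches $f_b$, and is supported in $M^\diamond=\{m\in M(F)\mid D_{G/M}(m)\ne0\}$.

The map $G(F)\times M^\diamond\rw G(F)$, $(x,m)\mapsto x^{-1}mx$, is a submersion. Choose $\beta\in C_c^\infty(G(F))$ of integral $1$, and let $f\,dg$ be the image of the measure $\beta\,dx\otimes|D_{G/M}|f_M\,dm$. Then $f\in C_c^\infty(G(F))$. Comparing the Weyl integration formulas of $G$ and $M$, we see that for strongly regular $\gamma\in G(F)$, the integral $O_\gamma(f)$ is the sum of $O_m(f_M)$ over the $M(F)$-classes of elements $m$ that are $G(F)$-conjugate to $\gamma$. Summing over the classes above $a$ gives
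\[ SO_a(f)=\sum_{a_M\mapsto a}SO_{a_M}(f_M)=\sum_{a_M\mapsto a}SO_{a_M}(f_b), \]
and this equals $STO_a(\phi)$ by \eqref{eq:sto}.\qed

\end{document}
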